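\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fv}{\mathfrak v}
\newcommand{\bv}{\mathbf v}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\epsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Exponential mixing and the Bernoulli property for time changes of partially hyperbolic homogeneous flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every smooth time change of a partially hyperbolic homogeneous flow on a compact quotient of a semisimple Lie group is exponentially mixing of all orders and Bernoulli, provided that the stable and unstable subgroups act with a spectral gap. This covers all accessible flows. For groups with finite center the gap is necessary for exponential mixing of the original flow, and if there are also no compact factors it holds for every K flow.
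\end{abstract}

\tableofcontents

\section{Introduction and results}

A time change moves points along the orbits of a given flow at a new speed. Ergodicity and positivity of entropy are unaffected, but mixing properties can be created or lost. This paper concerns two of the strongest such properties, exponential mixing and the Bernoulli property, for time changes of partially hyperbolic homogeneous flows.

In zero entropy the effect of a time change is delicate. Linear flows on tori and nilflows can be made mixing \cite{Fa,AFRU}, while time changes of horocycle flows are rigid \cite{Ra86} and mix polynomially \cite{FU}. A mixing volume preserving Anosov flow is always Bernoulli \cite{Ra74}, but its rate of mixing is hard to determine. The theorems of Dolgopyat \cite{Do} and Liverani \cite{Li} need $C^1$ strong foliations or a contact form, and a time change usually destroys both. Tsujii and Zhang \cite{TZ} removed these hypotheses in dimension three. Recently Khoule, Manso, Ndiaye and War \cite{KMNW} proved exponential mixing, for all equilibrium states, of smooth time changes of geodesic flows on closed real hyperbolic manifolds.

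Much less is known when the center is larger than the flow direction. For the homogeneous flows themselves, the K property is due to Dani \cite{Da} and the Bernoulli property to Kanigowski \cite{Ka}. Dong \cite{Dong} proved that all smooth time changes of an \emph{accessible} homogeneous flow are K. He conjectured that the K and Bernoulli properties persist under smooth time changes in general. We know of no earlier result that gives the Bernoulli property, or any rate of mixing, for arbitrary smooth time changes of, say, a diagonal flow on a compact quotient of $SL_3(\R)$.

Let $G$ be a connected semisimple Lie group (complex groups are regarded as real), $\Gamma$ a cocompact lattice, and $m$ the Haar probability measure on $M=G/\Gamma$. Let $g_t$ be the flow generated by $X\in\g=\operatorname{Lie}(G)$. For a positive $\tau\in C^\infty(M)$, the time change $g^\tau_t$ is generated by $\tau^{-1}X$. It preserves the probability measure $m^\tau$ proportional to $\tau m$. Let $H$ be the subgroup generated by the stable and unstable horospherical subgroups of $g_t$. Our only hypothesis is a spectral gap:
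\begin{equation}\tag{SG}
\text{$H$ has no almost invariant vectors in $L^2_0(M,m)$.}
\end{equation}
Here $L^2_0$ is the space of functions of mean zero. Note that (SG) forces $g_t$ to be partially hyperbolic.

\begin{theorem}\label{main}
Assume {\rm(SG)}, and let $\tau\in C^\infty(M)$ be positive. There are $\gamma>0$ and constants $C_k$ such that for all $f_0,\dots,f_k\in C^1(M)$ and $t_0\le\dots\le t_k$,
\begin{equation}\label{mix}
\Big|\int\prod_{j=0}^k f_j\circ g^\tau_{t_j}\,dm^\tau-\prod_{j=0}^k\int f_j\,dm^\tau\Big|
\le C_k\,e^{-\gamma\min_j(t_{j+1}-t_j)}\prod_{j=0}^k\|f_j\|_{C^1}.
\end{equation}
Moreover, $g^\tau_t$ is a Bernoulli flow.
\end{theorem}

We call a flow \emph{exponentially mixing} if \eqref{mix} holds for $k=1$. The second theorem describes the range of the hypothesis and shows that it is sharp.

\begin{theorem}\label{range}
\begin{itemize}
\item[\rm(a)] If $g_t$ is accessible, then {\rm(SG)} holds.
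\item[\rm(b)] If $G$ has finite center, then {\rm(SG)} holds if and only if $g_t$ is exponentially mixing.
\item[\rm(c)] If $G$ has finite center and no compact factors, then {\rm(SG)} holds if and only if $g_t$ is K. For irreducible $\Gamma$ it holds whenever $g_t$ has positive entropy.
\end{itemize}
\end{theorem}

By (a), the K property in the main theorem of \cite{Dong} improves to exponential mixing and the Bernoulli property. By (b), exponential mixing of a homogeneous flow survives every smooth time change. By (c), Dong's conjecture on the K and Bernoulli properties holds for groups with finite center and no compact factors. The examples include frame flows and geodesic flows of all compact rank one locally symmetric spaces. They also include the non-accessible flow $(\text{geodesic},\text{horocycle})$ on a compact irreducible quotient of $SL_2(\R)^2$. By Abramov's formula and Ornstein's theorem \cite{Or}, if $\int\tau\,dm=1$ then $g_t^\tau$ is even measurably isomorphic to $g_t$.

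As in \cite{Do}, the proof studies operators twisted by a frequency $b$ in the flow direction. We show that, uniformly in $b$, unstable averaging takes functions that are Lipschitz along stable leaves to functions that are H\"older along stable leaves. We also show that the twisted representations have a spectral gap, uniformly for $b$ away from $0$. A renewal argument, similar in spirit to coupling \cite{Yo}, turns these two facts into exponential mixing. The Bernoulli property then follows from a theorem of Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKR}.

Both facts are proved through a dichotomy. If the strong bundles of the time change are smooth, they generate an action of the universal cover of $H$. Otherwise one of them contains a self-similar rough function, which produces cancellation. This kind of dichotomy comes from Tsujii's templates \cite{Ts} and from \cite{TZ}, and a version of it appears in \cite{KMNW}. The main new difficulty is the center, along which the functions oscillate without control. We remove it by a van der Corput argument with iterated commutators. A long commutator is almost trivial in $G$, but the time change still sees it.

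The proof uses that $M$ is compact and that $\tau$ is $C^\infty$. It treats only the smooth invariant measure, and we do not consider stable ergodicity. When $G$ has compact factors, we do not know whether every K flow satisfies (SG) (see \cite{KeS}), and we prove nothing about flows that do not.

In \S\ref{S2} we fix notation and define the twisted representations. The dichotomy is developed in \S\ref{S3}, and \S\ref{S4} contains the smoothing and cancellation estimates. The two uniform estimates are proved in \S\ref{S5}, and Theorems \ref{main} and \ref{range} in \S\ref{S6}.

\section{Preliminaries}\label{S2}

We assume (SG) until \S\ref{SSrange}. Constants $C>0$ and exponents $\beta\in(0,1]$ may change from line to line. They depend on $G,\Gamma,X,\tau$ and on auxiliary objects once these are fixed, but never on the frequency $b$ or on a base point.

\subsection{Homogeneous flows}

Inversion identifies $G/\Gamma$ with $\Gamma\backslash G$. After changing the sign of $X$, we take $M=\Gamma\backslash G$ and $g_t(x)=xa_t$, where $a_t=\exp(tX)$. Elements of $\g$ act as left invariant vector fields. We put $\sigma(g)f(x)=f(xg)$, and $|g|$ is the distance from $g$ to $e$ in a left invariant Riemannian metric. We write $A_t$ for the automorphism $g\mapsto a_{-t}ga_t$ and for its differential.

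Decompose $\g=\bigoplus_\mu\g_\mu$ according to the real parts $\mu$ of the eigenvalues of $-\ad X$, which we call \emph{weights}. Then
\[
\|A_t|_{\g_\mu}\|\le C(1+|t|)^Ce^{\mu t}.
\]
By the Killing form, the weights of each simple ideal are symmetric about $0$. Fix $\lambda>0$ smaller than every positive weight. Let $\g^+,\g^0,\g^-$ be the sums of the spaces of positive, zero and negative weight, and let $G^\pm=\exp\g^\pm$. The letters $u$ and $s$ denote elements of $G^+$ and $G^-$ respectively.

The algebra $\h=\operatorname{Lie}(H)$ is generated by $\g^\pm$ and normalized by $\g^0$, so it is an ideal. Let $\fl\subset\g^0$ be the complementary ideal and $L$ its connected subgroup. Write $X=X'+X''$ with $X'\in\h$ and $X''\in\fl$. We also regard $G^\pm$ as subgroups of the universal cover $\tilde H$ of $H$.

Let $\h_1$ be a simple ideal of $\h$, with connected subgroup $H_1$ and largest weight $\mu_1$. We call $\fv=\h_1\cap\g_{\mu_1}$ a \emph{top space}, and put $V=\exp\fv$. Comparing weights gives
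\begin{equation}\label{top}
[\fv,\g^+]=0,\qquad[\fv,\g]\subset\g^0+\g^+.
\end{equation}
By the Poincar\'e--Birkhoff--Witt theorem, the ideal $\h_1$ generated by $\fv$ is spanned by $\fv$ and its iterated brackets with $\g^-$. Hence $\g^0+\g^-$ and the top spaces together generate $\g$.

We use the following two theorems. The first is a special case of the regularity theorem of Katok and Spatzier.

\begin{theorem}[\cite{KaS}]\label{KS}
Let $Y_1,\dots,Y_n$ generate the Lie algebra $\g$. If $W\in L^2(M)$ and the distributions $Y_i^\ell W$ lie in $L^2(M)$ for all $i$ and $\ell$, then $W\in C^\infty(M)$.
\end{theorem}

\begin{theorem}[\cite{DKR}]\label{DKR}
A $C^2$ diffeomorphism of a compact manifold that preserves a smooth probability measure and is exponentially mixing for $C^1$ functions is Bernoulli.
\end{theorem}

\subsection{Averages and the spectral gap}

Choose an even smooth probability density on $\g^\pm$, supported in the unit ball and positive near $0$. Rescale it by $\eps\in(0,1]$ and let $\nu^\pm_\eps$ be its image under $\exp$. Put $\nu^\pm=\nu_1^\pm$. For unitary representations $\varrho$ of $G^\pm$, the operators $\varrho(\nu_\eps^\pm)$ are self-adjoint contractions. Fix a basis $(S_i)$ of $\g^-$ and put
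\[
N(h)^2=\|h\|^2+\sum_i\|d\varrho(S_i)h\|^2 .
\]
For $u,s$ in bounded sets, and with constants independent of $\varrho$,
\begin{equation}\label{basic}
\begin{gathered}
\|\varrho(s)h-h\|\le C|s|N(h),\qquad N(\varrho(\nu^-_\eps)h)\le C\eps^{-1}\|h\|,\\
\|(\varrho(u)-1)\varrho(\nu^+)\|+\|\varrho(\nu^+)(\varrho(u)-1)\|\le C|u| .
\end{gathered}
\end{equation}

Unit vectors $f_n$ in representations $\varrho_n$ are \emph{almost invariant} under a group if $\varrho_n(w)f_n-f_n\to0$ uniformly for $w$ in compact sets. For a connected Lie group it suffices to have convergence in mean square over a neighborhood of $e$, by the triangle inequality. A bounded product of unit balls of $G^+$ and $G^-$ contains a neighborhood of $e$ in $\tilde H$. So, for representations of $\tilde H$, almost invariance under $G^+$ and $G^-$ implies almost invariance under $\tilde H$. In particular (SG) is equivalent to
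\begin{equation}\label{SG}
\Big\|f-\int f\,dm\Big\|^2\le C\int\|\sigma(w)f-f\|^2\,d(\nu^++\nu^-)(w),\qquad f\in L^2(M,m).
\end{equation}

By Mautner's lemma, an eigenfunction of $g_t$ is invariant under $G^\pm$, and hence is constant. The same holds for the flow $a^0_t=\exp(tX_0)$, where $X_0$ is the hyperbolic part of $X$, so that $-\ad X_0=\mu$ on $\g_\mu$. Thus both flows are weakly mixing. The next lemma is the classical minimality of $G^+$.

\begin{lemma}\label{minimal}
For each nonempty open $O\subset M$ there is a compact $B_0\subset G^+$ such that $yB_0$ meets $O$ for every $y\in M$.
\end{lemma}

\begin{proof}
Let $O'$ be a ball with closure in $O$, and let $\delta$ be small. Cover $M$ by finitely many open sets such that any two points $x,x'$ in one of them satisfy $x'=xu\exp Y$ with $|u|\le1$, $Y\in\g^0+\g^-$ and $\|Y\|\le\delta$. By weak mixing there is $t>0$ such that $a_t^0$ moves some point of each set into $O'$. Given $y$, take $x=ya^0_{-t}$ and such a point $x'$. Then $y\,(a^0_{-t}ua^0_t)\exp(\Ad(a^0_{-t})Y)\in O'$, and the last factor has size $O(\delta)$. Hence $y\,(a^0_{-t}ua^0_t)\in O$.
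\end{proof}

\subsection{Time change of a flow}

Rescaling time, we assume $\int\tau\,dm=1$. Put $\tau_t(x)=\int_0^t\tau(xa_r)\,dr$, so that $g^\tau_{\tau_t(x)}(x)=xa_t$. Up to sign, the functionals of \cite{KK,Dong} are
\[
c(x,s)=\int_0^\infty\big(\tau(xsa_t)-\tau(xa_t)\big)\,dt,\qquad
c(x,u)=-\int_0^\infty\big(\tau(xua_{-t})-\tau(xa_{-t})\big)\,dt .
\]
They define right actions of $G^+$, $G^-$ and $\R$ on $\hat M=M\times\R$:
\[
(x,r)w=(xw,\,r+c(x,w))\quad(w\in G^\pm),\qquad (x,r)a_t=(xa_t,\,r-\tau_t(x)).
\]
These actions preserve $\hat m=m\times dr$ and commute with translations in $r$. From the definitions,
\begin{equation}\label{equiv}
zwa_t=za_tA_t(w)\qquad(z\in\hat M,\ w\in G^\pm).
\end{equation}
The generators are $\hat X=X-\tau\partial_r$ and $\hat Y=Y+\theta(Y)\partial_r$ for $Y\in\g^\pm$, where
\begin{equation}\label{theta}
\theta(Y)=\mp\int_0^\infty\big((A_{\mp t}Y)\tau\big)\circ g_{\mp t}\,dt\qquad(Y\in\g^\pm).
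\end{equation}
The fields $Y+\theta(Y)\tau^{-1}X$ span the strong bundles of $g_t^\tau$, as in \cite{Dong}.

A \emph{word} is an element $w$ of the free product $G^+*G^-$, and $\bar w$ denotes its value in $H$. Words act on $\hat M$ by $(x,r)w=(x\bar w,r+c(x,w))$, which extends the cocycle $c$. For a word $w$, or for $w=a_t$, let $\Pi(w)F(z)=F(zw)$ on $L^2(\hat M)$. The Fourier transform in $r$ decomposes $\Pi$ into the unitary \emph{twisted representations} on $L^2(M,m)$,
\[
\pi_b(w)f=e^{ibc(\cdot,w)}\sigma(\bar w)f,\qquad \pi_b(a_t)f=e^{-ib\tau_t}\sigma(a_t)f\qquad(b\in\R).
\]
We write $P_b=\pi_b(\nu^+)$, and $N_b$ for the norm $N$ of $\pi_b$.

\begin{lemma}\label{cocycle}
There is $\alpha\in(0,\frac12]$ such that the following hold, uniformly for group elements in bounded sets.
\begin{itemize}
\item[\rm(a)] For $w\in G^\pm$ we have $|c(x,w)|\le C|w|$, and so $\|\pi_b(w)-\sigma(w)\|\le C|b||w|$. The functions $c(\cdot,w)$ and $\theta(Y)$ are $\alpha$-H\"older.
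\item[\rm(b)] All derivatives of $c(x,u)$, taken in $u$ and in $x$ along $\g^0+\g^+$, are continuous and bounded. For $S\in\g^-$, all derivatives of $\theta(S)$ along $\g^0+\g^-$ are continuous.
\item[\rm(c)] For $v\in V$ and $g\in H_1$, we have $|c(xg,v)-c(x,v)|\le C|g|^{3/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $c(x,u)=-\int_0^\infty\phi_t(xa_{-t})\,dt$ with $\phi_t(y)=\tau(yA_{-t}(u))-\tau(y)$. Then $\|\phi_t\|_{C^j}\le C_j|A_{-t}(u)|\le C_je^{-\lambda t}|u|$, and for any $\alpha\le1$,
\[
|\phi_t(xga_{-t})-\phi_t(xa_{-t})|\le C|A_{-t}(u)|\,|A_{-t}(g)|^\alpha .
\]
For small $\alpha$ this is integrable in $t$, which gives (a). In the situation of (c) the bound is $C(1+t)^Ce^{-(1-\alpha)\mu_1t}|g|^\alpha$, so we may take $\alpha=3/4$. For (b), differentiate under the integral. A derivative in $x$ along $\g^0+\g^+$ costs only a polynomial in $t$, and a derivative in $u$ retains the exponential decay. The assertions about $c(x,s)$ and $\theta$ are proved in the same way.
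\end{proof}

\section{Stable and unstable bundles of the time change}\label{S3}

We call the time change \emph{regular} if $\theta(Y)\in C^\infty(M)$ for all $Y\in\g^+\cup\g^-$, and \emph{rough} otherwise. Replacing $X$ by $-X$ interchanges $\g^+$ and $\g^-$ and does not affect Theorem \ref{main}. So in the rough case we may and do assume that $\theta(S)\notin C^\infty(M)$ for some $S\in\g^-$.

\subsection{Regular time changes}

The vanishing of the mean in the next proof is an infinitesimal form of the averaging argument in \cite{Dong}. Put $l_t=\exp(tX'')\in L$.

\begin{proposition}\label{regular}
In the regular case, the actions of $G^\pm$ on $\hat M$ extend to a smooth action of $\tilde H$. In particular $\pi_b$ is a representation of $\tilde H$. Moreover there is $\varphi\in C^\infty(M)$ of mean $1$ such that, with $\varphi_t=\int_0^t\sigma(l_r)\varphi\,dr$,
\begin{align}
\sigma(l_t)c(\cdot,w)-c(\cdot,w)&=\varphi_t-\sigma(\bar w)\varphi_t\quad\text{for every word $w$},\label{commute}\\
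\pi_b(a_t)&=\pi_b(\exp tX')\,e^{-ib\varphi_t}\sigma(l_t).\label{factor}
\end{align}
\end{proposition}

\begin{proof}
Let $\mathcal L$ be the Lie algebra generated by the smooth fields $\hat Y$, $Y\in\g^\pm$. Its elements have the form $Y+\phi\,\partial_r$ with $Y\in\h$ and $\phi\in C^\infty(M)$. Each $\phi$ has mean zero, because this holds for the generators by \eqref{theta}, and for all brackets.

By \eqref{equiv}, $[\hat X,\hat Y]=\widehat{[X,Y]}$ for the generators. So every element of $\mathcal L$ lies in a finite dimensional $\ad\hat X$-invariant subspace of $\mathcal L$. If $\phi\,\partial_r\in\mathcal L$, then $\phi$ therefore lies in a finite dimensional $X$-invariant subspace of $L^2_0$, and $\phi=0$ by weak mixing. Hence the projection $\mathcal L\to\h$ is an isomorphism. Its inverse $Y\mapsto\hat Y=Y+\theta(Y)\partial_r$ takes values in complete vector fields, so it integrates to an action of $\tilde H$.

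The field $\hat X-\widehat{X'}=X''-\varphi\,\partial_r$, where $\varphi=\tau+\theta(X')$, commutes with the generators of $\mathcal L$. Its flow $(x,r)\mapsto(xl_t,r-\varphi_t(x))$ thus commutes with $\tilde H$. This gives \eqref{commute} and \eqref{factor}.
\end{proof}

\subsection{Rough time changes}

\begin{lemma}\label{selfsimilar}
In the rough case there are $S\in\g^-$, numbers $\zeta,T_0>0$, a top space $\fv$ and $Y\in\fv$ such that $W=\theta(S)$ has the following properties.
\begin{itemize}
\item[\rm(a)] The function $\phi=W-e^{-\zeta T_0}W\circ g_{T_0}$ is smooth.
\item[\rm(b)] $Y^\ell W\notin L^2(M)$ for all large $\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{theta}, $\theta(S)-\theta(A_tS)\circ g_t$ is smooth for all $S\in\g^-$ and $t\in\R$. So $\mathfrak s=\{S\in\g^-:\theta(S)\in C^\infty\}$ is a proper $A_t$-invariant subspace. The quotient $\g^-/\mathfrak s$ contains a line or a plane on which $A_t$ acts as $e^{-\zeta t}$ times a rotation, with $\zeta>0$. Take $S\notin\mathfrak s$ representing one of its vectors, and let $T_0$ be a period of the rotation. This gives (a).

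Since $W$ is not smooth, Lemma \ref{cocycle}(b) and Theorem \ref{KS} give $Y$ in a top space with $Y^\ell W\notin L^2$ for some $\ell$. The domains of the powers of $Y$ in $L^2$ decrease, so (b) follows.
\end{proof}

Fix these objects. For $k\ge1$, a tuple $\bv=(v_{i,j})_{1\le i\le k,\ j=0,1}\in V^{2k}$ and $\omega\in\{0,1\}^k$, put $v_\omega=\prod_iv_{i,\omega_i}$ and $|\omega|=\sum_i\omega_i$. Define
\[
\Psi(x,\bv)=\sum_\omega(-1)^{|\omega|}W(xv_\omega).
\]
This $k$-th order difference of $W$ is rarely small, in the following sense. It is essential that $\eta$ does not depend on $k$.

\begin{proposition}\label{smallball}
Let $\eta=\lambda/(2\zeta)$. For each $k$ there are $C,\beta>0$ with the following property. For every $\delta\in(0,1)$ there are independent random elements $u\in G^+$ and $v_{i,j}\in V$, all of size at most $C\delta^\eta$, with the $v_{i,j}$ identically distributed, such that
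\[
\mathbb P\big(|\Psi(xu,\bv)|<\delta/C\big)\le C\delta^\beta\qquad\text{for all }x\in M.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: rescaling.} For $x\in M$, $t\in T_0\mathbb N$ and $u\in G^+$, put $W_{x,t}(u)=e^{\zeta t}W(xA_{-t}(u))$. Iterating Lemma \ref{selfsimilar}(a) gives
\[
W_{x,t}(u)=W(xa_tu)+R_{x,t}(u),\qquad
R_{x,t}(u)=\sum_{r\in T_0\mathbb N,\ 0<r\le t}e^{\zeta r}\phi\big(xa_{t-r}A_{-r}(u)\big).
\]
Fix an integer $d>\zeta/\lambda$. In exponential coordinates, the derivatives of order $d$ of $R_{x,t}$ are bounded on compact sets, uniformly in $x$ and $t$. By Taylor's formula, $W_{x,t}$ is a polynomial of degree less than $d$ plus a member of a fixed family that is bounded and equicontinuous on compact sets. Also, $|Y^\ell R_{x,t}|\le C_\ell$ on all of $G^+$ for each $\ell\ge d$.

Fix $\ell\ge\max(k,d)$ with $Y^\ell W\notin L^2$. Write $\partial_aF(y)=F(ya)-F(y)$, where $a=\exp(\rho Y)$. As $\rho\to0$, the functions $\rho^{-\ell}\partial_a^\ell W$ converge to $Y^\ell W$ as distributions, so they are not uniformly bounded. Fix $\rho>0$ such that $|\partial_a^\ell W|>(C_\ell+1)\rho^\ell$ on a nonempty open set. By Lemma \ref{minimal} there is a closed ball $B_0\subset G^+$ with
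\begin{equation}\label{nondeg}
\sup_{B_0}|\partial_a^\ell W_{x,t}|\ge\rho^\ell\qquad\text{for all }x,t.
\end{equation}

\emph{Step 2: one scale.} Let $B_1\subset V$ be a closed ball containing $e,a,\dots,a^\ell$. Put $B=B_0\times B_1^{2k}$, a subset of the group $\mathcal Y=G^+\times V^{2k}$. Consider all functions on $\mathcal Y$ of the form
\begin{equation}\label{Phi}
\Phi(u,\bv)=\sum_\omega(-1)^{|\omega|}W_{x_\omega,t}(uv_\omega),\qquad x_\omega\in M,\quad t\in T_0\mathbb N .
\end{equation}
Apply $\partial_a$ once in each variable $v_{i,0}$, and $\ell-k$ more times in $v_{1,0}$. Only the term $\omega=0$ survives, and at $\bv=e$ we obtain $\partial_a^\ell W_{x_0,t}(u)$. So \eqref{nondeg} gives $\|\Phi\|_B:=\sup_B|\Phi|\ge2c_0$, where $c_0=2^{-\ell-1}\rho^\ell$.

Since $V$ is central in $G^+$, Step 1 gives $\Phi=Q+\Phi_0$. Here $Q$ is a polynomial of degree less than $d$, and $\Phi_0$ lies in a fixed family that is bounded and equicontinuous on compact sets. We have $\|Q\|_B\le\|\Phi\|_B+C\le C'\|\Phi\|_B$. Hence the functions $\Phi/\|\Phi\|_B$ are equicontinuous on compact sets. So there is a compact neighborhood $\mathcal O$ of $e$ in $\mathcal Y$ such that every $\Phi$ satisfies $|\Phi|\ge c_0$ on $y_\Phi\mathcal O\mathcal O$ for some $y_\Phi\in B$. Therefore, if $y$ is uniformly distributed in $B$,
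\begin{equation}\label{onescale}
\mathbb P\big(|\Phi|\ge c_0\text{ on }y\mathcal O\big)\ge p,
\end{equation}
with $p\in(0,1)$ independent of $\Phi$.

\emph{Step 3: many scales.} Take $T\in T_0\mathbb N$ so large that $A_{-T}(B)A_{-2T}(B)\cdots A_{-jT}(B)\subset\mathcal O$ for all $j$. Let $n=\lfloor\log(1/\delta)/(2\zeta T)\rfloor$, and let $y_n,\dots,y_{2n-1}$ be independent and uniform in $B$. Define
\[
(u,\bv)=A_{-nT}(y_n)\,A_{-(n+1)T}(y_{n+1})\cdots A_{-(2n-1)T}(y_{2n-1}).
\]
The coordinates are independent, the $v_{i,j}$ have the same law, and all have size at most $Ce^{-\lambda nT}\le C'\delta^\eta$.

For $n\le j<2n$, write $(u,\bv)=(u',\bv')A_{-jT}(y_jy'')$, where $(u',\bv')$ depends only on $y_n,\dots,y_{j-1}$, and $y''\in\mathcal O$. By centrality of $V$,
\[
\Psi(xu,\bv)=e^{-\zeta jT}\Phi_j(y_jy''),
\]
where $\Phi_j$ is the function \eqref{Phi} with $t=jT$ and $x_\omega=xu'v'_\omega$. By \eqref{onescale}, the event that $|\Phi_j|\ge c_0$ on $y_j\mathcal O$ has probability at least $p$, conditionally on $y_n,\dots,y_{j-1}$. This event depends only on $y_n,\dots,y_j$, and it implies $|\Psi(xu,\bv)|\ge c_0e^{-2\zeta nT}\ge c_0\delta$. All $n$ events fail with probability at most $(1-p)^n\le C\delta^\beta$.
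\end{proof}

\section{Preparatory results on averages and commutators}\label{S4}

\subsection{Smoothing along $H$}

The first lemma uses a standard argument from harmonic analysis on Lie groups \cite{Ch,RS}.

\begin{lemma}\label{smooth}
For every unitary representation $\varrho$ of $\tilde H$, every $g\in\tilde H$ and $\eps\in(0,1]$,
\[
\|(\varrho(g)-1)\varrho(\nu_\eps^+)\varrho(\nu^-_\eps)\|\le C\eps^{-C}|g|^\beta ,
\]
with constants independent of $\varrho$.
\end{lemma}

\begin{proof}
We may assume $0<|g|\le1$. Put $D=\varrho(g)-1$, $A=\varrho(\nu_\eps^+)\varrho(\nu^-_\eps)$ and $B=AA^*$. Then $\|DA\|^2\le2\|DB\|$ and $\|DB^j\|^2\le2\|DB^{2j}\|$. So it suffices to bound $\|DB^n\|$ for one power $n$ of $2$.

We have $B^n=\varrho(\Phi_*\psi)$. Here $\Phi:(\g^+\times\g^-\times\g^-\times\g^+)^n\to\tilde H$ is the product of exponentials, and $\psi$ is a density supported in a fixed ball with $\|\psi\|_{C^1}\le C\eps^{-C}$. Since $\g^\pm$ generate $\h$, the map $\Phi$ has full rank somewhere when $n$ is large. Then $J=\det(D\Phi\,D\Phi^*)$ is a nonzero analytic function, so $\{J\le2\delta\}$ has volume $O(\delta^\beta)$ in the ball.

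Multiply $\psi$ by a smooth function of $J/\delta$ that vanishes for $J\le\delta$ and equals $1$ for $J\ge2\delta$. This changes $\Phi_*\psi$ by at most $C\eps^{-C}\delta^\beta$ in total variation. A right invariant field $Z$ on $\tilde H$ lifts to the field $D\Phi^*(D\Phi\,D\Phi^*)^{-1}Z$, which is $O(J^{-1})$ and has divergence $O(J^{-2})$. Integrating by parts, the $Z$-derivative of the truncated measure has total variation $O(\eps^{-C}\delta^{-2})$. Hence $\|DB^n\|\le C\eps^{-C}(\delta^\beta+\delta^{-2}|g|)$. Take $\delta=|g|^{1/3}$.
\end{proof}

\begin{lemma}\label{lowfreq}
There is $\beta_1\in(0,1]$ such that for $b\in\R$, $j=1,2$, and $g\in H$ with $|g|\le1$,
\begin{equation}\label{low}
\|(\sigma(g)-1)P_b^jh\|\le C(1+|b|)\,|g|^{\beta_1}N_b(h).
\end{equation}
In the regular case, $\|(\pi_b(g)-1)P_bh\|\le C|g|^{\beta_1}N_b(h)$ for $g\in\tilde H$.
\end{lemma}

\begin{proof}
Let $N_b(h)=1$ and $h'=\sigma(\nu_\eps^+)\sigma(\nu_\eps^-)h$. By \eqref{basic} and Lemma \ref{cocycle}(a),
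\[
\|P_b^jh-P_b^jh'\|\le C(1+|b|)\eps .
\]
The operator $P_b^j$ is an average of operators $\pi_b(u)$ with $u$ bounded, and
\[
\|\sigma(g)\pi_b(u)-\pi_b(u)\sigma(u^{-1}gu)\|\le C|b||g|^\alpha .
\]
So Lemma \ref{smooth} bounds the left side of \eqref{low} by $C(1+|b|)(\eps+|g|^\alpha)+C\eps^{-C}|g|^\beta$. Take $\eps$ to be a small power of $|g|$. In the regular case, repeat the argument with $\pi_b$ in place of $\sigma$. The errors involving $b$ are then absent.
\end{proof}

\subsection{Iterated commutators}

In this subsection the time change is rough. For $\xi\in\R$ and $\bv\in V^{2k}$, define words
\[
w_0=s=\exp(\xi S),\qquad
w_i=\big(v_{i,1}w_{i-1}v_{i,1}^{-1}\big)^{-1}\big(v_{i,0}w_{i-1}v_{i,0}^{-1}\big)\quad(1\le i\le k).
\]

\begin{lemma}\label{expansion}
Fix $k$. If $|\xi|$ and $\eps$ are small and all $|v_{i,j}|\le\eps$, then uniformly in $x$,
\[
|\bar w_k|=O(\eps^k),\qquad c(x,w_k)=\xi\,\Psi(x,\bv)+O\big(\eps^k+|\xi|^{1+\alpha}\big).
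\]
\end{lemma}

\begin{proof}
The word $w_k$ is trivial whenever $v_{i,1}=v_{i,0}$ for some $i$. For $E\subset\{1,\dots,k\}$, let $\bv^E$ be obtained from $\bv$ by replacing $v_{i,1}$ with $v_{i,0}$ for all $i\in E$. If $\Sigma$ has bounded derivatives of order $k$, then
\begin{equation}\label{mixed}
\sum_E(-1)^{|E|}\Sigma(\bv^E)=O(\eps^k),
\end{equation}
since this is a mixed difference of order $k$. Taking $\Sigma=\log\bar w_k$ gives the first claim.

Since $V$ is abelian, $w_k$ is the product, in a fixed order, of the $2^k$ blocks $v_\omega s^{(-1)^{|\omega|}}v_\omega^{-1}$. By the cocycle identity, $c(x,w_k)$ is a sum over the letters of this product. Write it as $c^-+c^+$, where $c^-$ collects the letters $s^{\pm1}$ and $c^+$ the letters in $V$. Both are well defined on the free product, so $c^+=0$ when $w_k$ is trivial.

Each block has value $O(|\xi|)$ in $G$. Also $c(y,s^{\pm1})=\pm\xi W(y)+O(|\xi|^{1+\alpha})$, and $W$ is $\alpha$-H\"older. Therefore
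\[
c^-=\xi\,\Psi(x,\bv)+O(|\xi|^{1+\alpha}).
\]

It remains to estimate $c^+$. Its $j$-th term has the form $c(xs^{e_j}z_jv_j',v_j)$. Here $v_j=v_\omega^{\pm1}$ and $v_j'\in\{e,v_\omega\}$ for some $\omega$. The element $s^{e_j}z_j$ is the value of an initial product of blocks, and $e_j$ is the total exponent of $s$ in that product. Since $H_1$ is normal and contains $V$, we have $z_j\in H_1$. At $\xi=0$ we have $z_j=e$, and $\partial_\xi z_j$ is a sum of vectors $\pm(\Ad(v_\omega)S-S)$. These lie in $\g^0+\g^+$ by \eqref{top}. Hence
\[
z_j=n_jp_j,\qquad n_j\in H_1\cap G^-,\quad p_j\in\exp\big(\h_1\cap(\g^0+\g^+)\big),\quad |n_j|=O(\xi^2),
\]
with $p_j$ a smooth function of $(\xi,\bv)$. By Lemma \ref{cocycle}(c),
\[
c^+=\Sigma(\bv)+O(|\xi|^{3/2}),\qquad \Sigma(\bv)=\sum_jc(xs^{e_j}p_jv_j',v_j).
\]
By Lemma \ref{cocycle}(b), $\Sigma$ has bounded derivatives in $\bv$, uniformly in $x$ and $\xi$. For $E\ne\emptyset$ the word belonging to $\bv^E$ is trivial, so $\Sigma(\bv^E)=O(|\xi|^{3/2})$. Now \eqref{mixed} gives $c^+=O(\eps^k+|\xi|^{3/2})$, and $\alpha\le\frac12$ completes the proof.
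\end{proof}

\begin{proposition}\label{highfreq}
In the rough case, $\|P_bh\|\le C|b|^{-\beta}N_b(h)$ for all $|b|\ge1$.
\end{proposition}

\begin{proof}
We may assume that $|b|$ is large and $N_b(h)=1$. Put $\kappa=\alpha/4$ and
\[
\xi_0=|b|^{-1+\kappa},\qquad\delta=|b|^{-\kappa/2},\qquad\eps=\delta^\eta .
\]
Fix $k\ge4/(\beta_1\kappa\eta)$, so that $\eps^{k\beta_1}\le|b|^{-2}$. Let $(u,\bv)$ be given by Proposition \ref{smallball}. Independently of it, let $\xi=\xi'-\xi''$, with $\xi',\xi''$ independent and uniform in $[0,\xi_0]$.

Put $f=P_b^2h$ and $I(w)=\langle\pi_b(w)f,f\rangle$. By \eqref{basic},
\[
\|P_bh\|^2=\langle f,h\rangle\le\|\E\,\pi_b(\exp\xi'S)f\|+C\xi_0 .
\]
Squaring gives $\|P_bh\|^4\le2\,\E I(w_0)+C\xi_0^2$. Again by \eqref{basic}, $\pi_b(v_{i,0})$ moves $f$ by $O(\eps)$. So every word $w$ satisfies
\[
|I(w)|\le\|\E\,\pi_b(v_{i,0}wv_{i,0}^{-1})f\|+C\eps .
\]
Square this, using $v_{i,1}$ as an independent copy of $v_{i,0}$, and average over $w=w_{i-1}$. We obtain $(\E|I(w_{i-1})|)^2\le2\,\E I(w_i)+C\eps^2$. By induction,
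\begin{equation}\label{vdc}
\|P_bh\|^{2^{k+2}}\le C\big(|\E I(w_k)|+\eps+\xi_0\big).
\end{equation}

By Lemmas \ref{lowfreq} and \ref{expansion}, $\|\sigma(\bar w_k)f-f\|\le C|b|\eps^{k\beta_1}\le C|b|^{-1}$. Also $|b|\xi_0^{1+\alpha}\le|b|^{-\alpha/2}$. Hence
\[
I(w_k)=\int e^{ib\xi\Psi(x,\bv)}|f(x)|^2\,dm(x)+O(|b|^{-\alpha/2}).
\]
Averaging over $\xi$ and then over $\bv$ gives
\[
|\E I(w_k)|\le C\int\vartheta\,|f|^2\,dm+C|b|^{-\alpha/2},\qquad
\vartheta(x)=\E\min\Big(1,\frac{1}{|b|^\kappa|\Psi(x,\bv)|}\Big).
\]
Finally, $\|\sigma(u)|f|-|f|\|\le\|\pi_b(u)f-f\|\le C\eps$. By invariance of $m$ and Proposition \ref{smallball},
\[
\int\vartheta\,|f|^2\,dm\le\sup_x\E\,\vartheta(xu)+C\eps\le C\big(\delta^\beta+|b|^{-\kappa/2}+\eps\big).
\]
So every term on the right of \eqref{vdc} is bounded by a negative power of $|b|$.
\end{proof}

\section{Estimates uniform in the frequency}\label{S5}

The two results of this section hold for every smooth time change.

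\subsection{Uniform smoothing}

\begin{theorem}\label{uniformsmooth}
For $F\in L^2(\hat M)$ with $N(F)<\infty$, and $s\in G^-$,
\[
\|(\Pi(s)-1)\Pi(\nu^+)F\|\le C|s|^\beta N(F).
\]
\end{theorem}

\begin{proof}
We may assume $|s|\le1$. By Plancherel's theorem it suffices to prove the estimate for each $\pi_b$, with constants independent of $b$. In the regular case this is Lemma \ref{lowfreq}. In the rough case, use \eqref{low} and Lemma \ref{cocycle}(a) when $|b|\le|s|^{-\beta_1/2}$, and Proposition \ref{highfreq} otherwise.
\end{proof}

\subsection{Uniform spectral gap}

Let $\nu^0$ be the law of $a_t$ for $t$ uniform in $[-1,1]$, and put $\nu=\nu^++\nu^-+\nu^0$.

\begin{theorem}\label{uniformgap}
For every $b_0>0$ there is $C$ such that for all $|b|\ge b_0$ and $f\in L^2(M,m)$,
\[
\|f\|^2\le C\int\|\pi_b(w)f-f\|^2\,d\nu(w).
\]
\end{theorem}

\begin{proof}
Otherwise there are $|b_n|\ge b_0$ and unit vectors $f_n$ that are almost invariant for $\pi_{b_n}$ under $G^+$, $G^-$ and $\{a_t\}$. Then $|f_n|$ is almost invariant under $\sigma(G^\pm)$, so $|f_n|\to1$ in $L^2$ by \eqref{SG}. We may therefore assume $|f_n|\equiv1$. For integers $j\ge1$,
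\[
\|\pi_{jb_n}(w)f_n^j-f_n^j\|\le j\|\pi_{b_n}(w)f_n-f_n\|.
\]
Letting $j=j_n$ tend to infinity slowly, we may also assume $|b_n|\to\infty$.

In the rough case, put $h_n=\pi_{b_n}(\nu^-)f_n$. Then $N_{b_n}(h_n)\le C$ and $\|P_{b_n}h_n\|\to1$, contrary to Proposition \ref{highfreq}. It remains to treat the regular case. Steps 1 and 2 below are vacuous if $H=G$.

\emph{Step 1: the derivatives of $c$ along $\fl$ are coboundaries.} Fix $Y\in\fl$. Since $L$ commutes with $H$, the derivative $Yc$ is a cocycle. So
\[
\sigma_t(w)=e^{it\,Yc(\cdot,w)}\sigma(\bar w)\qquad(t\in\R)
\]
is a unitary representation of $G^+*G^-$. Put $y_n=\exp(tY/b_n)$. Then $b_n\big(c(xy_n,w)-c(x,w)\big)\to t\,Yc(x,w)$, uniformly for $x\in M$ and $w$ in compact subsets of $G^\pm$. Hence the functions $\bar f_n\cdot\sigma(y_n)f_n$ are almost invariant for $\sigma_t$. Thus $1$ lies in the spectrum of $R_t=\frac12(\sigma_t(\nu^+)+\sigma_t(\nu^-))$ for every real $t$.

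The operator $R_t$ depends analytically on $t$, and by \eqref{SG} the point $1$ is a simple isolated eigenvalue of $R_0$. For small $t$, the spectrum of $R_t$ near $1$ is therefore a single eigenvalue, which must equal $1$. It has an eigenvector $\phi_t$ analytic in $t$, with $\phi_0=1$. By strict convexity, $\sigma_t(w)\phi_t=\phi_t$ for $\nu^\pm$-almost every $w$, and hence for every word. Differentiating at $t=0$ gives
\[
Yc(\cdot,w)=\psi^Y-\sigma(\bar w)\psi^Y,\qquad\psi^Y=\operatorname{Im}\phi_0'\in L^2(M).
\]

\emph{Step 2: extension to $L$.} Integrate the last identity along one parameter subgroups of $L$ and take products. For every $l\in L$ we obtain a real $\psi_l\in L^2_0$ with
\begin{equation}\label{psil}
\sigma(l)c(\cdot,w)-c(\cdot,w)=\psi_l-\sigma(\bar w)\psi_l\qquad\text{for all words }w.
\end{equation}
It is unique because $H$ is ergodic, so $\psi_{ll'}=\psi_l+\sigma(l)\psi_{l'}$. Hence $\varrho_n(l)=e^{-ib_n\psi_l}\sigma(l)$ is a unitary representation of $L$. By \eqref{psil} it commutes with $\pi_{b_n}(w)$.

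It follows that $\bar f_n\cdot\varrho_n(l)f_n$ is almost invariant under $\sigma(G^\pm)$, uniformly in $l\in L$. By \eqref{SG} there are constants $z_n(l)$ of modulus one with
\[
\varrho_n(l)f_n=z_n(l)f_n+o(1),\qquad\text{uniformly in }l\in L.
\]
So $\varrho_n(l)f_n=f_n+o(1)$ uniformly over all commutators $l$. Since $L$ is semisimple, products of boundedly many commutators cover a neighborhood of $e$. Thus $\varrho_n(l_t)f_n=f_n+o(1)$ uniformly for small $t$.

\emph{Step 3: the mean of $\tau$.} Comparing \eqref{commute} with \eqref{psil} gives $\varphi_t=\psi_{l_t}+t$. So \eqref{factor} becomes
\[
\pi_{b_n}(a_t)=e^{-ib_nt}\,\pi_{b_n}(\exp tX')\,\varrho_n(l_t).
\]
Each of the three operators $\pi_{b_n}(a_t)$, $\pi_{b_n}(\exp tX')$ and $\varrho_n(l_t)$ moves $f_n$ by $o(1)$, uniformly for small $t$. Hence $e^{-ib_nt}\to1$ uniformly on an interval. This is impossible, since $|b_n|\to\infty$.
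\end{proof}

\section{Exponential mixing and the Bernoulli property}\label{S6}

We now return to the time change itself. Unless stated otherwise, norms and inner products on $M$ are those of $L^2(m^\tau)$. We write $U_rf=f\circ g^\tau_r$.

\subsection{An unstable averaging operator}

For a continuous function $f$ on $M$, put $\hat f(x,r)=U_rf(x)$. This function on $\hat M$ is invariant under $a_t$. For $F\in C_c(\hat M)$, put $\cI F(x)=\int_\R F((x,0)a_t)\,dt$, so that $\widehat{\cI F}(z)=\int_\R F(za_t)\,dt$. The change of variables $(x,t)\mapsto(x,0)a_t$ gives
\begin{equation}\label{dual}
\int_M\cI F\cdot h\,dm^\tau=\int_{\hat M}F\,\hat h\,d\hat m .
\end{equation}
In particular $\|\cI F\|\le C\|F\|$, where $C$ depends only on the support of $F$.

Let $\cD^\pm\supset C^1(M)$ be the algebra of continuous $f$ such that $w\mapsto\hat f(zw)$, $w\in G^\pm$, is differentiable at $e$, with differential continuous in $z$. Let $\nabla^\pm f(x)$ be this differential at $z=(x,0)$, and put $|f|_\pm=\|\nabla^\pm f\|$. The differential at $(x,r)$ is $\nabla^\pm U_rf(x)$. By \eqref{equiv},
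\[
\nabla^\pm U_rf(x)=\nabla^\pm f(g^\tau_rx)\circ A_t,\qquad\text{where }\tau_t(x)=r.
\]
So, with $\lambda'=\lambda/\max\tau$, for $r\ge0$ we have
\begin{equation}\label{contract}
|U_{\mp r}f|_\pm\le Ce^{-\lambda'r}|f|_\pm,\qquad|U_{\pm r}f|_\pm\le Ce^{Cr}|f|_\pm .
\end{equation}
The same bounds hold for the supremum norm of $\nabla^\pm$. Let $\chi\in C_c^\infty(\R)$, regarded as a function on $\hat M$. If $f\in\cD^-$, and $F\in C_c(\hat M)$ has continuous derivatives along $G^-$, then $\cI F\in\cD^-$ and
\begin{equation}\label{transfer}
N(\chi\hat f)\le C(\|f\|+|f|_-),\qquad|\cI F|_-\le CN(F).
\end{equation}
Here the constants depend on $\chi$ and on the support of $F$. The second bound follows by differentiating under the integral, using \eqref{equiv}.

For $\chi\ge0$, define a bounded nonnegative operator $\Delta$ on $L^2(m^\tau)$ by
\begin{equation}\label{form}
\langle\Delta f,h\rangle=\frac12\iint\chi(z)\chi(zu)\big(\hat f(zu)-\hat f(z)\big)\overline{\big(\hat h(zu)-\hat h(z)\big)}\,d\nu^+(u)\,d\hat m(z).
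\end{equation}
By \eqref{dual} and the symmetry of $\nu^+$, for continuous $f$ we have
\begin{equation}\label{DeltaF}
\Delta f=\cI F,\qquad F=(\Pi(\nu^+)\chi)\,\chi\hat f-\chi\,\Pi(\nu^+)(\chi\hat f).
\end{equation}

\begin{lemma}\label{poincare}
There are $\chi$ and $K\ge1$ such that $\|\Delta\|\le1$ and
\[
\|f\|^2\le K\big(\langle\Delta f,f\rangle+|f|_-^2\big)\qquad\text{for all $f\in\cD^-$ of mean zero.}
\]
\end{lemma}

\begin{proof}
The condition $\|\Delta\|\le1$ can be arranged afterwards, by scaling $\chi$. Let $\chi_0\ge0$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Suppose that the inequality fails for $\chi(r)=\chi_0(r/(3n))$ and $K=e^{n^2}$, for every $n$, and let $f_n$ be a counterexample of norm $1$. Put
\[
F_n=n^{-1/2}\chi_0(r/n)\,\hat f_n .
\]
The norms $\|F_n\|$ are bounded. We claim that $\int\|\Pi(w)F_n-F_n\|^2d\nu(w)\to0$. The variation of the cutoff contributes $O(n^{-2})$. The variation of $\hat f_n$ contributes nothing for $w=a_t$. It contributes $O(e^{-n^2})$ for $w\in G^+$, by \eqref{form}, and $O(e^{Cn-n^2})$ for $w\in G^-$, by \eqref{contract}. This proves the claim.

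By Theorem \ref{uniformgap}, for each $b_0>0$ the part of $F_n$ with frequencies $|b|\ge b_0$ tends to zero. On the remaining part, $\|\pi_b(w)-\sigma(w)\|\le Cb_0$. As $b_0$ is arbitrary,
\[
\int\|\sigma(w)F_n-F_n\|^2\,d(\nu^++\nu^-)(w)\to0,
\]
where $\sigma$ acts on the variable $x$. Applying \eqref{SG} for each $r$, we get
\[
\frac1n\int_{-n}^{n}\operatorname{dist}_{L^2(m)}(U_rf_n,\mathbb C)^2\,dr\to0 .
\]
But $m$ and $m^\tau$ are comparable, and $U_rf_n$ is at distance $1$ from the constants in $L^2(m^\tau)$. This is a contradiction.
\end{proof}

\subsection{The renewal argument}

Fix $\chi$ and $K$ as in Lemma \ref{poincare}.

\begin{proposition}\label{decay}
There is $\gamma>0$ such that for $f\in\cD^-$ of mean zero, $h\in\cD^+$ and $T\ge0$,
\[
|\langle U_Tf,h\rangle|\le Ce^{-\gamma T}(\|f\|+|f|_-)(\|h\|+|h|_+).
\]
\end{proposition}

\begin{proof}
Fix $h$ with $\|h\|+|h|_+\le1$. Let $\mathcal B$ be the set of $f\in\cD^-$ of mean zero with $\|f\|\le1$ and $|f|_-^2\le1/(2K)$. For $T\in\R$ put
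\[
\Theta(T)=\sup_{f\in\mathcal B}|\langle U_Tf,h\rangle|\le1 .
\]
Let $Q=1-\Delta$, so that $0\le Q\le1$. For $f\in\mathcal B$, Lemma \ref{poincare} gives
\begin{equation}\label{Qcontract}
\|Qf\|^2\le\|f\|^2-\langle\Delta f,f\rangle\le(1-K^{-1})\|f\|^2+|f|_-^2\le1-\frac1{2K}.
\end{equation}
By \eqref{form} and \eqref{contract}, $|\langle\Delta f,U_{-T}h\rangle|\le C|U_{-T}h|_+\le Ce^{-\lambda'T}$ for $T\ge0$. Hence
\begin{equation}\label{insert}
\langle U_Tf,h\rangle=\langle Qf,U_{-T}h\rangle+O(e^{-\lambda'T}).
\end{equation}

We split $Qf$ into pieces according to their regularity along stable leaves. Let $F$ be as in \eqref{DeltaF}. The function $\Pi(\nu^+)\chi$ is H\"older by Lemma \ref{cocycle}(a), and $N(\chi\hat f)\le C$ by \eqref{transfer}. So Theorem \ref{uniformsmooth} gives
\[
\|F\|\le C,\qquad\|\Pi(s)F-F\|\le C|s|^\beta .
\]
For small $\delta>0$, put $F_j=\Pi(\nu^-_{2^{-j}\delta})F$. These functions are supported in a fixed compact set and have continuous derivatives along $G^-$. They satisfy $\|F_j-F\|\le C(2^{-j}\delta)^\beta$ and $N(F_j)\le C2^j/\delta$. They also have integral zero, because $\int F\,d\hat m=\langle\Delta f,1\rangle=0$. Define
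\[
f_0=f-\cI F_0,\qquad f_j=\cI(F_{j-1}-F_j)\quad(j\ge1).
\]
Then $Qf=\sum_{j\ge0}f_j$ in $L^2$. Each $f_j$ lies in $\cD^-$, has mean zero, and satisfies $|f_j|_-\le C2^j/\delta$. By \eqref{Qcontract}, we have $\|f_j\|\le q_j$, where
\[
q_0=\Big(1-\frac1{2K}\Big)^{1/2}+C\delta^\beta,\qquad q_j=C(2^{-j}\delta)^\beta\quad(j\ge1).
\]
Fix $\delta$ so that $\sum_jq_j<1$.

By \eqref{contract} there are times $t_j=C(1+j)$, independent of $f$ and $h$, such that $q_j^{-1}U_{t_j}f_j\in\mathcal B$. Thus \eqref{insert} yields
\[
\Theta(T)\le\sum_{j\ge0}q_j\,\Theta(T-t_j)+Ce^{-\lambda'T}\qquad(T\ge0).
\]
Choose $\gamma\in(0,\lambda']$ so small that $q:=\sum_jq_je^{\gamma t_j}<1$. For any $T_1$, the finite number $\Theta^*=\sup_{T\le T_1}e^{\gamma T}\Theta(T)$ satisfies $\Theta^*\le\max(1,q\Theta^*+C)$. So it is bounded independently of $T_1$ and $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
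Put $f=\prod_{j=1}^kU_{t_j-t_1}f_j$. By the Leibniz rule and the supremum norm version of \eqref{contract},
\[
\|f\|+|f|_-\le C_k\prod_{j=1}^k\|f_j\|_{C^1}.
\]
Apply Proposition \ref{decay} to $f-\int f\,dm^\tau$, with $h=\bar f_0$ and $T=t_1-t_0$. This splits off the factor $\int f_0\,dm^\tau$, and \eqref{mix} follows by induction on $k$. For each $t\ne0$, the map $g_t^\tau$ is then an exponentially mixing $C^\infty$ diffeomorphism preserving a smooth measure. It is Bernoulli by Theorem \ref{DKR}.
\end{proof}

\subsection{The spectral gap condition}\label{SSrange}

\begin{proof}[Proof of Theorem \ref{range}]
(a) The accessibility classes are the orbits of $H$. They have measure zero unless $H=G$. Since $M$ is compact, convolution with a smooth bump function on $G$ is a compact operator on $L^2(M)$. Almost invariant vectors for $G$ in $L^2_0$ would therefore yield an invariant one, which is impossible.

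(b) One direction is Theorem \ref{main} with $\tau=1$. Conversely, suppose that (SG) fails. The space $L^2_0(M,m)$ is a Hilbert sum of irreducible representations of $G$, each of the form $\pi\otimes\pi'$ with respect to $H\times L$. The failure of (SG) means that $\pi$ can be taken arbitrarily close to the trivial representation. By the description of the spherical unitary dual near the trivial representation \cite{Ko}, such a $\pi$ is a tensor product of trivial representations and of complementary series of rank one factors, with parameters close to the endpoint. So for any $\eps>0$ we can choose $\pi$ whose spherical function at $a^0_t$ is at least $c_\pi e^{-\eps t}$ for all $t\ge0$, with $c_\pi>0$. Tensoring the spherical vector with a smooth unit vector of $\pi'$ gives $f\in C^\infty(M)$ of mean zero with
\[
\langle\sigma(a^0_t)f,f\rangle_{L^2(m)}\ge c_\pi e^{-\eps t}.
\]
On the other hand, $a_t^0=a_t\exp(t(X_0-X))$, and $\Ad(\exp t(X_0-X))$ grows polynomially. If $g_t$ mixed at rate $e^{-\gamma t}$, the left side would be $O(t^Ce^{-\gamma t})$. This is a contradiction for $\eps<\gamma$.

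(c) By Theorem \ref{main}, (SG) implies the K property. For the converse, recall that $M$ is finitely covered by a product of irreducible quotients $\Gamma_i\backslash G_i$, where the $G_i$ are normal subgroups of $G$. If $\h\cap\operatorname{Lie}(G_i)=0$ for some $i$, then dividing by the other factors gives a nontrivial factor of $g_t$ with zero entropy, so $g_t$ is not K. Otherwise $H$ contains a simple factor of each $G_i$. By the strong spectral gap for irreducible lattices \cite[Introduction]{KeS}, this simple factor has no almost invariant vectors in $L^2_0(\Gamma_i\backslash G_i)$. Hence (SG) holds on the product, and so on $M$. If $\Gamma$ is irreducible, there is only one $G_i$, and the condition $\h\ne0$ is equivalent to positive entropy.
\end{proof}

\end{document}
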